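\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\PC}{\Pi_{\mathcal C}}

\title{Optimal Adaptation to Arbitrary Black-box Predictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The limits of testing a Gaussian mean with black-box predictions of unknown accuracy are known when the predictions are orthogonal, they span at most half of the space, and the separation curve has an invariance property. We remove all three restrictions. For any predictions and any separation curve, we characterize the required sample size up to universal constants, and up to a factor $1+o(1)$ as the level tends to zero. This rests on a general fact: once it is optimized over priors, the second-moment lower bound is tight for every alternative in the Gaussian sequence model. The worst-case cost of adaptation is a dimension of the cone generated by the predictions. For $m$ predictions with common cosine similarity $\rho$, it has order $1+\frac{1-\rho}{\rho}\log(1+\rho\sqrt m)$ and is attained by an explicit test.
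\end{abstract}

\section{Introduction}

A prediction of an unknown parameter tells a test where to look. If the prediction is good, the test can spend its power on one direction and escape the curse of dimensionality. If there are many predictions and nobody knows which are good, the test has to hedge, and hedging costs observations.

\citet{kania} formalized this trade-off in the Gaussian sequence model. They found the rate of an oracle that knows the accuracy of each prediction, and showed that not knowing the accuracies costs a factor $\sqrt m$ for $m$ orthogonal predictions. For predictions that are not orthogonal, they obtained upper and lower bounds that do not match.

In this work, we give matching bounds for all predictions. The main difficulty is that the adaptive alternative is a union of convex pieces with no symmetry, so there is no obvious test or prior to analyze. We therefore solve the testing problem for an arbitrary set of alternatives, and then study the sets that predictions produce.

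\noindent\textbf{Outline.} Section \ref{sec:overview} states the results, and Section \ref{sec:minimax} records basic facts about the framework. Section \ref{sec:general} treats a general alternative, Section \ref{sec:arbitrary} arbitrary predictions, and Section \ref{sec:equi} equicorrelated predictions. Section \ref{sec:discussion} describes what remains open. The longer proofs are in the supplementary material.

\noindent\textbf{Notation.} We write $P_\theta^n=\mathcal N(\theta,I_d/n)$ for real $n>0$, and $P_\pi^n$ for its mixture under a prior $\pi$. The Euclidean norm of a vector or tensor is $\norm\cdot$. A test is a measurable $\psi:\R^d\to[0,1]$. Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. A test is \emph{valid} if $E_0\psi\le\alpha$, and \emph{powerful} on $\Theta$ if $E_\theta\psi\ge1-\beta$ for all $\theta\in\Theta$. Constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $\alpha$ and $\beta$. ``If and only if $n\gtrsim g$'' means that $n\ge Cg$ is sufficient and $n\ge cg$ is necessary.

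\subsection{Overview of main results}\label{sec:overview}

We observe $X\sim P_\theta^n$ and are given nonzero predictions $\hat\theta_1,\dots,\hat\theta_m\in\R^d$. Let $h_i=\norm{\hat\theta_i}$ and $\hat u_i=\hat\theta_i/h_i$. Let $\hat U$ be the matrix with columns $\hat u_i$, and let $\Sigma=\hat U^T\hat U$. For a separation $\epsilon>0$ and accuracies $r\in\R_+^m$, the oracle's alternative is
\[
\Theta(\epsilon,r)=\{\theta:\norm\theta\ge\epsilon\text{ and }\norm{\theta-\hat\theta_i}\le r_i\text{ for all }i\}.
\]
A \emph{separation curve} is a map $\tilde\epsilon:\R_+^m\to(0,\infty]$. It is \emph{attainable} if some valid test is powerful for
\[
H_0:\theta=0\quad\text{versus}\quad H_1:\theta\in\Theta(\tilde\epsilon)=\bigcup_r\Theta(\tilde\epsilon(r),r).
\]
The information carried by the accuracies is measured by
\[
\gamma(\epsilon,r)=\inf\{\norm z:\hat U^Tz\ge A(\epsilon,r)\},\qquad A_i(\epsilon,r)=\frac{\epsilon^2+h_i^2-r_i^2}{2h_i}.
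\]
If $\operatorname{rank}\hat U<d$ and $\Theta(\epsilon,r)$ meets the sphere of radius $\epsilon$, this is the minimal projection $\gamma_*(\epsilon,r)$ of \citet{kania}. In this case, when $\operatorname{rank}\hat U\le d/2$, their Theorem 2 gives the oracle rate $\gamma^{-2}\wedge\sqrt d\,\epsilon^{-2}$. For $m\le d/2$ orthogonal predictions, their Theorems 3 and 4 give the adaptive rate $\sqrt m\,\gamma^{-2}\wedge\sqrt d\,\epsilon^{-2}$, where the lower bound is for curves with the following property.

\begin{property}\label{prop:inv}
If $\tilde\epsilon(r)=\epsilon<\infty$ and $\gamma(\epsilon,r')=\gamma(\epsilon,r)$, then $\tilde\epsilon(r')=\epsilon$.
\end{property}

\noindent\textbf{Which curves are attainable?} For $\Theta\subseteq\R^d$, let $n_*(\Theta)$ be the infimum of the $n$ for which a valid test is powerful on $\Theta$. Define
\[
\Lambda_\Theta(t)=\inf_\pi\log E\,e^{t\inner{\theta}{\theta'}},\qquad \K_\Theta(t)=\inf_\pi\KL(P_\pi^t\,\|\,P_0^t),
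\]
where $\pi$ ranges over finitely supported priors on $\Theta$, and $\theta,\theta'$ are independent draws from $\pi$. The corresponding thresholds are
\[
\tau_a(\Theta)=\inf\{t>0:\Lambda_\Theta(t)\ge a\},\qquad \nu_a(\Theta)=\inf\{t>0:\K_\Theta(t)\ge a\},\qquad\tau=\tau_1.
\]
For a sequence $M=(M_j)_{j\ge1}$ of tensors $M_j\in(\R^d)^{\otimes j}$ with $\norm{M_j}\le1$, put
\[
[\theta]_M=\sup_{j\ge1}\ j^{-1/2}\,\big|\inner{M_j}{\theta^{\otimes j}}\big|^{1/j}.
\]

\begin{theorem}[Sample size for every separation curve]\label{thm:general}
Let $\Theta=\Theta(\tilde\epsilon)$ for arbitrary predictions and an arbitrary curve, or let $\Theta$ be any other subset of $\R^d$. Put $a=\log\frac1\alpha$, $b=\log\frac1\beta$ and $b'=\log\frac1{1-\beta}<a$. Then:
\begin{enumerate}
\item[(i)] $\big(1-\sqrt{b'/a}\big)^2\,\nu_a\le n_*\le\big(1+\sqrt{b/a}\big)^2\,\nu_a$.
\item[(ii)] $\tau_a\le\nu_a\le2\tau_a$.
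\item[(iii)] If $\alpha,\beta\le1/4$, then $\tau_{a+b}/12\le n_*\le4\tau_{a+b}$.
\item[(iv)] $(2e\tau)^{-1}\le\sup_M\inf_{\theta\in\Theta}[\theta]_M^2\le16e\,\tau^{-1}$.
\end{enumerate}
In particular, $\tilde\epsilon$ is attainable if and only if $n\gtrsim\tau(\Theta(\tilde\epsilon))$.
\end{theorem}

Part (i) gives $n_*=(1+o(1))\nu_a$ as $\alpha\to0$ with $\beta$ fixed, uniformly in the dimension, the predictions and the curve. The factor $2$ in (ii) is attained when $\Theta$ is a single point. The constants in (iii) do not depend on the error probabilities. Part (iv) describes the attainable curves without priors: $\tilde\epsilon$ is attainable if and only if some $M$ satisfies $n[\theta]_M^2\gtrsim1$ throughout $\Theta(\tilde\epsilon)$. Tensors of order one correspond to linear tests such as the oracle's, and those of order two to weighted chi-squared tests.

\noindent\textbf{The cost of adaptation.} Let $\mathcal C$ be the convex cone generated by the predictions, and let $\PC$ be the projection onto it. We call
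\[
\D=\tau\big(\{\theta:\norm{\PC\theta}\ge1\}\big)
\]
the \emph{detection dimension} of the predictions.

\begin{theorem}[Adaptivity gap for arbitrary predictions]\label{thm:gap}
There is a valid test that is powerful on $\Theta(\epsilon,r)$ for every $(\epsilon,r)$ with
\[
n\gtrsim\frac{\D}{\gamma^2(\epsilon,r)}\wedge\frac{\sqrt d}{\epsilon^2}.
\]
Conversely, if a valid test is powerful on every $\Theta(\epsilon,r)$ with $n\ge G/\gamma^2(\epsilon,r)$, then $G\gtrsim\D$.
\end{theorem}

Thus $\D$ is the worst-case factor lost against the oracle rate. It always satisfies $1\le\D\lesssim\sqrt{\operatorname{rank}\hat U}$.

To get a bound at each fixed $r$ under Property \ref{prop:inv}, we localize $\D$. Let $\mathcal H$ be the convex hull of the predictions. For $\epsilon\ge0$, define
\[
\Gamma_\epsilon(\theta)=\sup_{v\in\mathcal H\setminus\{0\}}\frac{\big[\inner v\theta-\frac12(\norm\theta^2-\epsilon^2)_+\big]_+}{\norm v},\qquad
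\D(\epsilon,\gamma)=\gamma^2\,\tau(\{\Gamma_\epsilon\ge\gamma\}).
\]
Put $g(\epsilon,\gamma)=\D(\epsilon,\gamma)\,\gamma^{-2}\wedge\sqrt d\,\epsilon^{-2}$, reading the first term as $\infty$ when $\gamma=0$.

\begin{theorem}[Optimal curves for arbitrary predictions]\label{thm:curve}
Consider pairs $(\epsilon,r)$ with $\epsilon>0$ and $\gamma=\gamma(\epsilon,r)<\infty$.
\begin{enumerate}
\item[(i)] Some attainable curve with Property \ref{prop:inv} has $\tilde\epsilon(r)=\epsilon$ if and only if $n\gtrsim g(\epsilon,\gamma)$.
\item[(ii)] A single valid test is powerful on $\Theta(\sqrt2\,\epsilon,r)$ for all pairs with $n\gtrsim g(\epsilon,\gamma/2)$.
\end{enumerate}
\end{theorem}

We always have $\D(\epsilon,\gamma)\le\D$. For orthogonal predictions and $0<\gamma\le\epsilon$, we have $\D(\epsilon,\gamma)\asymp\sqrt m$. Hence Theorems \ref{thm:gap} and \ref{thm:curve} contain the orthogonal rate of \citet{kania}, now with no condition on $m$.

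\noindent\textbf{Equicorrelated predictions.} Suppose that all pairwise cosine similarities equal $\rho\in[0,1)$. This covers orthogonal predictions and the simulation design of \citet{kania}. Let $x(\theta)=\Sigma^{-1/2}\hat U^T\theta\in\R^m$, and let $\theta^\perp$ be the component of $\theta$ orthogonal to the predictions. With $\phi(z)=e^{z^2}-1$, define the norms
\[
\norm x_\phi=\inf\Big\{c>0:\sum_i\phi(x_i/c)\le\sqrt m\Big\},\qquad
\norm\theta_\star=\max\Big\{\frac{|\sum_ix_i(\theta)|}{\sqrt m},\ \norm{x(\theta)}_\phi,\ \frac{\norm{\theta^\perp}}{(d-m)^{1/4}}\Big\}.
\]
The last entry is omitted when $m=d$. Call a curve \emph{symmetric} if it is unchanged by permuting the entries of $r$.

\begin{theorem}[Closed form for equicorrelated predictions]\label{thm:equi}
The explicit test of Section \ref{sec:equi} is valid, and it is powerful at every $\theta$ with $n\norm\theta_\star^2\gtrsim1$. If the predictions have equal norms, a symmetric curve $\tilde\epsilon$ is attainable if and only if $n\norm\theta_\star^2\gtrsim1$ throughout $\Theta(\tilde\epsilon)$. For any norms and $m\ge2$,
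\begin{equation}\label{eq:Drho}
\D\asymp1+\frac{1-\rho}{\rho}\,\log\big(1+\rho\sqrt m\big),
\end{equation}
which is read as $1+\sqrt m$ at $\rho=0$.
\end{theorem}

For equal norms, symmetry is weaker than Property \ref{prop:inv}, and one test is optimal for all symmetric curves at once. The rate improves even for orthogonal predictions: if only $s$ of the $A_i(\epsilon,r)$ are positive, the factor $\sqrt m$ falls to $s\log(1+\sqrt m/s)$. For $\rho=1/2$, the worst-case gap is $\log m$, whereas the two projection tests of \citet{kania} only guarantee $\sqrt m$ and $m$. Section \ref{sec:equi} gives the details.

\subsection{Related work}

The model, the oracle benchmark and Property \ref{prop:inv} come from \citet{kania}. Their Theorem 5 gives an upper bound for arbitrary predictions in terms of the intrinsic dimension of $\Sigma^2$. They point out that the accompanying lower bound, their Lemma 7, is loose.

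The closest work on general alternatives is that of \citet{apv}. For a subset $T$ of the unit sphere, they introduce $\kappa(T)=\inf_\pi\norm{\inner\theta{\theta'}}_{\psi_1}$. They prove that the detection radius is at least of order $\kappa(T)^{-1/2}$, and that this is tight under a regularity condition suited to a coordinate counting test. Since $\kappa\asymp1/\tau$ (Section \ref{sec:minimax}), Theorem \ref{thm:general} shows that their bound is tight for every $T$. The lower bound is the classical second-moment method \citep{ingster}, and its expansion in moments of the overlap is standard \citep{kwb}. \citet{wei} study testing over convex cones, \citet{kim} gives sharp dependence on $\alpha$ and $\beta$ for dense and Sobolev alternatives, and \citet{nagda} study the passage from weak to strong testing in Gaussian models.

Our proofs combine known tools. The quantity $\K_\Theta$ is the optimal worst-case growth rate of an e-value \citep{ghk}, and the optimality condition we use for it is due to \citet{csiszar}. We use the reverse hypercontractivity of \citet{borell}; its application to converse bounds in testing follows \citet{liu}. Our comparison of $\K_\Theta$ with $\Lambda_\Theta$ takes place in the space of entire functions of \citet{bargmann}. The rate $s\log(1+\sqrt m/s)$ is familiar from sparse detection \citep{baraud,cct}.

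\section{Adaptation in the minimax framework}\label{sec:minimax}

For every prior and every $j$,
\begin{equation}\label{eq:moments}
E\inner\theta{\theta'}^j=\norm{E\,\theta^{\otimes j}}^2\ge0.
\end{equation}
Hence $Ee^{t\inner\theta{\theta'}}\le Ee^{t|\inner\theta{\theta'}|}\le2Ee^{t\inner\theta{\theta'}}$. Together with \eqref{eq:superlinear} below, this gives $\kappa\asymp1/\tau$.

For $t>0$ and $c\ge1$, the functions $\Lambda_\Theta$ and $\K_\Theta$ are nonnegative and satisfy
\begin{equation}\label{eq:superlinear}
\Lambda_\Theta(ct)\ge c\,\Lambda_\Theta(t),\qquad\K_\Theta(ct)\ge c\,\K_\Theta(t).
\end{equation}
The first inequality is Jensen's. For the second, the standardized version of $P_\pi^t$ arises from that of $P_\pi^{ct}$ through the Ornstein--Uhlenbeck kernel with correlation $c^{-1/2}$. This kernel multiplies entropy relative to the standard Gaussian by at most $1/c$ \citep[Theorem 5.2.1]{bgl}. It follows that $\tau_a\le\tau_{ca}\le c\tau_a$.

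From the definition, $\tau(c\Theta)=\tau(\Theta)/c^2$, and $\tau(\Theta)$ is the supremum of $\tau$ over finite subsets of $\Theta$, with $\tau(\emptyset)=0$. Any prior on $\Theta$ with bounded support may be used to bound $\Lambda_\Theta$ from above, since it can be discretized within $\Theta$. Randomization is immaterial for rates, because replacing $\psi$ by $I(\psi\ge1/2)$ at most doubles both errors.

\section{Inference with a general alternative}\label{sec:general}

Let $\Theta$ be finite, let $t<n$, and let $\pi$ attain $\K_\Theta(t)$. The logarithm of the likelihood ratio $dP^t_\pi/dP^t_0$ has a large mean under every $\theta\in\Theta$, but a large mean does not by itself give power. We spend the surplus $n-t$ on smoothing this ratio. The result is a Bayes factor test with the prior shrunk by $t/n$:
\begin{equation}\label{eq:test}
\psi(X)=I\Big(S(X)\ge\frac1\alpha\Big),\qquad S(x)=\sum_\vartheta\pi(\vartheta)\exp\Big(t\inner x\vartheta-\frac{t^2}{2n}\norm\vartheta^2\Big).
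\end{equation}

\begin{lemma}[Performance of the smoothed test]\label{lem:upper}
For every $\Theta$ and $0<t<n$, some valid test has type-II error at most $\exp\{-\frac{n-t}{t}(\K_\Theta(t)-a)\}$ on $\Theta$. For finite $\Theta$, the test \eqref{eq:test} has this property.
\end{lemma}

\subsection{Optimality of the test}

Smoothing also works in the other direction, and turns any good test into a statistic whose logarithm has a large mean.

\begin{lemma}[Lower bound for all tests]\label{lem:lower}
If a valid test is powerful on $\Theta$ at sample size $n$, then
\[
\K_\Theta(t)\ge a-\frac{t}{t-n}\,b'\quad\text{for all }t>n,\qquad \K_\Theta(4n)\ge b-2\log\frac1{1-\alpha}.
\]
\end{lemma}

The key step is to pass from relative entropy to the second moment. For a fixed prior the two can be very far apart. After minimizing over priors, they agree up to a factor two in the sample size. The proof adds imaginary noise to the data, which makes the sub-mean value property of $\log|F|$ available for entire functions $F$.

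\begin{lemma}[The second moment is tight]\label{lem:compare}
For every $\Theta$ and $t>0$, we have $\Lambda_\Theta(t/2)\le\K_\Theta(t)\le\Lambda_\Theta(t)$.
\end{lemma}

Appendix \ref{app:general} proves the three lemmas and deduces Theorem \ref{thm:general}.

\section{The cost of adapting to arbitrary predictions}\label{sec:arbitrary}

Let $r(\theta)$ be the vector of true errors $\norm{\theta-\hat\theta_i}$. The next lemma removes the accuracy vector from the problem.

\begin{lemma}[Geometry of the adaptive alternative]\label{lem:geometry}
We have $\Gamma_\epsilon(\theta)\le\norm{\PC\theta}$, with equality if $\norm\theta\le\epsilon$. If $\theta\in\Theta(\epsilon,r)$, then
\[
\gamma(\epsilon,r)\le\gamma(\epsilon,r(\theta))=\Gamma_\epsilon(\theta).
\]
For $0\le\gamma<\infty$, the union of the sets $\Theta(\epsilon,r)$ over all $r$ with $\gamma(\epsilon,r)=\gamma$ is
\[
\Theta_{\epsilon,\gamma}=\{\theta:\norm\theta\ge\epsilon\text{ and }\Gamma_\epsilon(\theta)\ge\gamma\}.
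\]
\end{lemma}

The two constraints that define $\Theta_{\epsilon,\gamma}$ can be treated separately, whatever the rank of $\hat U$.

\begin{lemma}[Rate at one point of a curve]\label{lem:pad}
For $\epsilon>0$ and $0\le\gamma<\infty$, we have $\tau(\Theta_{\epsilon,\gamma})\asymp g(\epsilon,\gamma)$.
\end{lemma}

Appendix \ref{app:arbitrary} proves these lemmas and Theorems \ref{thm:gap} and \ref{thm:curve}.

Two general bounds on $\D$ follow from Theorem \ref{thm:general}. First, take $M_2$ proportional to the projection onto the span of the predictions in part (iv). This gives $\D\lesssim\sqrt{\operatorname{rank}\hat U}$. Second, suppose that all pairwise cosine similarities are at least $\rho>0$. Every convex combination of the $\hat u_i$ then has norm at least $\sqrt\rho$, so $\norm{\PC\theta}\le\rho^{-1/2}\max_i\inner{\hat u_i}\theta_+$. A Bonferroni combination of the $m$ one-sided tests therefore gives $\D\lesssim\rho^{-1}\log(em)$.

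\section{The cost of adapting to equicorrelated predictions}\label{sec:equi}

Here $\Sigma=(1-\rho)I_m+\rho\mathbf 1\mathbf 1^T$, and $x(\theta)$ lists the coordinates of $\theta$ along the orthonormal columns of $\hat U\Sigma^{-1/2}$. Put $Z=\sqrt n\,x(X)$. Our test rejects when at least one of the following holds, the last being omitted if $m=d$:
\begin{equation}\label{eq:explicit}
\frac{|\sum_iZ_i|}{\sqrt m}\ge z_{1-\alpha/6},\qquad
\sum_i\Big(e^{Z_i^2/8}-\sqrt{4/3}\Big)\ge\sqrt{\frac{3m}\alpha},\qquad
n\norm{X^\perp}^2\ge\chi^2_{d-m,1-\alpha/3}.
\end{equation}

\begin{lemma}[Performance of the explicit test]\label{lem:explicit}
The test \eqref{eq:explicit} is valid, and it is powerful at every $\theta$ with $n\norm\theta_\star^2\gtrsim1$.
\end{lemma}

Let $\mathcal G$ be the group of orthogonal maps that permute the coordinates $x_i$ and act arbitrarily on the orthogonal complement of the predictions. Since $x(\hat u_i)=\Sigma^{1/2}e_i$, these maps permute the directions $\hat u_i$.

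\begin{lemma}[Optimality of the explicit test]\label{lem:orbit}
The orbit of any $\theta$ satisfies $\tau(\mathcal G\theta)\ge1/(8\norm\theta_\star^2)$.
\end{lemma}

Appendix \ref{app:equi} proves these lemmas and Theorem \ref{thm:equi}.

\subsection{Comparison with projection tests}

The standard and intrinsic projection tests of \citet{kania} have $\mathcal G$-invariant power. By Lemmas \ref{lem:explicit} and \ref{lem:orbit} and Theorem \ref{thm:general}, wherever one of them is powerful, so is \eqref{eq:explicit} with a constant times as many observations. The gain in the other direction can be large.

\noindent\textbf{Orthogonal predictions.} If $\rho=0$, then $x(\theta)\ge A(\epsilon,r)$ on $\Theta(\epsilon,r)$. So $n\gtrsim\norm{A_+}_\phi^{-2}$ suffices, while $\gamma=\norm{A_+}$. By Jensen's inequality, the Euclidean norm $y_{(s)}$ of the $s$ entries of a vector $y$ that are largest in absolute value satisfies
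\begin{equation}\label{eq:tops}
y_{(s)}^2\le s\log(1+\sqrt m/s)\,\norm y_\phi^2 .
\end{equation}
If $A_+$ has $s$ nonzero entries, then $n\gtrsim s\log(1+\sqrt m/s)/\gamma^2$ therefore suffices, without knowledge of $s$.

\noindent\textbf{Aligned predictions.} Let $\rho=1/2$ and $m<d$, and choose $r$ with $A(\epsilon,r)=(\gamma,0,\dots,0)$, where $\epsilon\ge2\gamma$. Then $\gamma(\epsilon,r)=\gamma$. Since $(\Sigma^{-1})_{11}\le2$, the alternative contains a $\theta$ of norm $\epsilon$ with $\hat U^T\theta=\gamma e_1$. Its squared intrinsic projection is $\norm{\hat U^T\theta}^2/\norm\Sigma_{\rm op}=2\gamma^2/(m+1)$. The prediction-based term in their Theorem 5 is thus at least of order $m/\gamma^2$, and that of the standard projection is $\sqrt m/\gamma^2$. The test \eqref{eq:explicit} needs only $\log(m)/\gamma^2$.

The intrinsic dimension also does not determine the worst-case gap. At $\rho=m^{-1/2}$ the intrinsic dimension of $\Sigma^2$ is at most $2$, while \eqref{eq:Drho} still gives $\D\asymp\sqrt m$.

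\section{Discussion}\label{sec:discussion}

The worst-case price of not knowing the accuracies is a property of the cone that the predictions generate. It is unchanged if a prediction is duplicated, or if a positive combination of existing predictions is added. More generally, for any alternative in this model, the best second-moment bound is the true rate.

Our general characterization is variational. We evaluate it in closed form for equicorrelated predictions, but we do not give a polynomial-time method for approximating $\D$, or for running an optimal test, when the predictions are arbitrary. We also leave open whether the factors $\sqrt2$ and $1/2$ in Theorem \ref{thm:curve}(ii) can be removed. No such factors occur in the other three theorems.

\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\section{Inference with a general alternative}\label{app:general}

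We use two known inequalities. The first is the variational bound
\begin{equation}\label{eq:DV}
\KL(Q\|P)\ge E_Q\log L-\log E_PL\qquad\text{for }L>0\text{ with }E_PL<\infty .
\end{equation}
The second is due to \citet{borell}. Let $V$ and $W$ be standard Gaussian vectors with cross-covariance $\eta I_d$, and let $f\ge0$. If $q<p<1$ and $\eta^2\le(1-p)/(1-q)$, then
\[
\norm{E[f(V)\mid W]}_q\ge\norm{f(V)}_p,
\]
where $\norm Y_q=(EY^q)^{1/q}$ and $\norm Y_0=\exp E\log Y$. If $0\le f\le1$, then $f^p\ge f$ for $0<p<1$. The choices $(p,q)=(1-\eta^2,0)$ and $(p,q)=(1/2,-1)$ therefore give
\begin{align}
E\log E[f(V)\mid W]&\ge\frac{\log Ef(V)}{1-\eta^2},\label{eq:R0}\\
E\,\frac1{E[f(V)\mid W]}&\le\frac1{(Ef(V))^2}\qquad\text{when }\eta=1/2.\label{eq:R1}
\end{align}
If $X\sim P_\theta^{t_1}$ and independent Gaussian noise $\xi$ makes $Y=X+\xi\sim P_\theta^{t_0}$, then the standardized versions of $X$ and $Y$ form such a pair with $\eta^2=t_0/t_1$. Either of them may play the role of $V$.

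\subsection{Performance of the smoothed test (Lemma \ref{lem:upper})}

\begin{proof}
First let $\Theta$ be finite, let $\pi$ attain $\K_\Theta(t)$, and put $L=dP_\pi^t/dP_0^t$. For $\theta\in\Theta$, differentiate the relative entropy along $(1-s)\pi+s\delta_\theta$ at $s=0$. This is legitimate because the log-likelihood ratios are bounded by a constant times $1+\norm x$. The derivative is nonnegative, which gives
\[
E_{P_\theta^t}\log L\ge\K_\Theta(t).
\]
Let $X\sim P_\theta^n$ and $Y=X+\xi\sim P_\theta^t$. A Gaussian integral shows that the statistic in \eqref{eq:test} is $S(x)=EL(x+\xi)$. Its null mean is one, so the test is valid by Markov's inequality.

Let $B=\{S<1/\alpha\}$ and $p=P_\theta^n(B)$, and suppose that $p>0$. By Jensen's inequality and \eqref{eq:R0} with $\eta^2=t/n$,
\[
\frac p\alpha\ge E[I(X\in B)\,L(Y)]=E[P(X\in B\mid Y)\,L(Y)]\ge\exp\Big(\frac n{n-t}\log p+\K_\Theta(t)\Big).
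\]
This rearranges to the stated bound.

For general $\Theta$, every finite $\Theta'\subseteq\Theta$ has $\K_{\Theta'}\ge\K_\Theta$. Hence the valid tests that meet the stated bound on $\Theta'$ form a nonempty weak$^*$ compact subset of $L^\infty$. These sets have the finite intersection property, so they have a common element.
\end{proof}

\subsection{Lower bound for all tests (Lemma \ref{lem:lower})}

\begin{proof}
Let $\psi$ be the test. Take $X\sim P_\theta^t$ and $Y=X+\xi\sim P_\theta^n$, and put $f(x)=E\psi(x+\xi)\in(0,1)$. The null mean of $f(X)$ is at most $\alpha$. For $\theta\in\Theta$, \eqref{eq:R0} gives $E\log f(X)\ge-\frac t{t-n}b'$. Averaging over a prior and applying \eqref{eq:DV} with $L=f$ proves the first bound.

Now take $t=4n$ and $L=1/(1-f)$. By \eqref{eq:R1} applied to $1-\psi$, the null mean of $L(X)$ is at most $(1-\alpha)^{-2}$. For $\theta\in\Theta$, Jensen's inequality gives $E\log L(X)\ge-\log E[1-\psi(Y)]\ge b$. The second bound follows from \eqref{eq:DV}.
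\end{proof}

\subsection{Tightness of the second moment (Lemma \ref{lem:compare})}

\begin{proof}
For $L=dP_\pi^t/dP_0^t$, Jensen's inequality gives
\[
\KL(P_\pi^t\|P_0^t)\le\log E_{P_0^t}L^2=\log Ee^{t\inner\theta{\theta'}},
\]
which is the upper bound.

Both sides of the lower bound are infima over finite subsets, so we may assume that $\Theta$ is finite. Put $s=t/2$. Let $\pi$ minimize $Ee^{s\inner\theta{\theta'}}$, and let $\mathcal E=e^{\Lambda_\Theta(s)}$ be the minimum. Define the entire function
\[
F(z)=\sum_\vartheta\pi(\vartheta)\,e^{s\,z^T\vartheta},\qquad z\in\mathbb C^d.
\]
Differentiating the quadratic objective in the direction $\delta_\theta-\pi$ gives
\begin{equation}\label{eq:equilibrium}
F(\theta)\ge\mathcal E\qquad\text{for every }\theta\in\Theta.
\end{equation}
Let $\zeta\sim\mathcal N(0,I_d/t)$ be independent of the observation $Y$, and put $L(y)=E|F(y+i\zeta)|^2$. If $Y\sim P_0^t$, then
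\[
EL(Y)=\sum_{\vartheta,\vartheta'}\pi(\vartheta)\pi(\vartheta')\exp\Big(\frac{s^2}{2t}\big(\norm{\vartheta+\vartheta'}^2-\norm{\vartheta-\vartheta'}^2\big)\Big)=\mathcal E,
\]
because $2s^2/t=s$.

If $Y\sim P_\theta^t$ with $\theta\in\Theta$, then $Y+i\zeta=\theta+W$, where the law of $W$ is invariant under multiplication by $e^{i\varphi}$. For each $w\in\mathbb C^d$, the function $\lambda\mapsto\log|F(\theta+\lambda w)|$ is subharmonic on $\mathbb C$. Hence
\[
\frac1{2\pi}\int_0^{2\pi}\log|F(\theta+e^{i\varphi}w)|\,d\varphi\ge\log F(\theta).
\]
The positive part of $\log|F|$ grows at most linearly, so we may average over $w=W$. Jensen's inequality and \eqref{eq:equilibrium} then give
\[
E\log L(Y)\ge2E\log|F(\theta+W)|\ge2\log\mathcal E.
\]
By \eqref{eq:DV}, every prior $\mu$ on $\Theta$ satisfies $\KL(P_\mu^t\|P_0^t)\ge2\log\mathcal E-\log\mathcal E=\Lambda_\Theta(t/2)$.
\end{proof}

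\subsection{Sample size for every separation curve (Theorem \ref{thm:general})}

\begin{proof}
We drop the subscript $\Theta$ and use \eqref{eq:superlinear} throughout.

\noindent\textbf{Part (i).} Let $s=\sqrt{b/a}$ and $t_0>\nu_a$. Take $t=(1+s)t_0$ and $n=(1+s)t$. Then $\K(t)\ge(1+s)a$, so Lemma \ref{lem:upper} gives a type-II error of at most $e^{-s^2a}=\beta$.

Conversely, suppose that a valid and powerful test exists at $n$. Let $s=\sqrt{b'/a}$ and $t=n/(1-s)$. Lemma \ref{lem:lower} gives $\K(t)\ge a-b'/s=(1-s)a$. Hence $\nu_a\le t/(1-s)=n/(1-s)^2$.

\noindent\textbf{Part (ii)} is immediate from Lemma \ref{lem:compare}. Parts (i) and (ii) together give $n_*\asymp\tau$.

\noindent\textbf{Part (iii).} Lemma \ref{lem:upper} with $t>\nu_{a+b}$ and $n=2t$ gives $n_*\le2\nu_{a+b}\le4\tau_{a+b}$. Conversely, suppose that a valid and powerful test exists at $n$. Since $2\log(4/3)\le\log2\le\min(a,b)/2$, Lemma \ref{lem:lower} gives $\K(2n)\ge a/2$ and $\K(4n)\ge b/2$. Therefore
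\[
\K(12n)\ge3\K(4n)\ge2\K(2n)+2\K(4n)\ge a+b,
\]
and $\tau_{a+b}\le\nu_{a+b}\le12n$.

\noindent\textbf{Part (iv), lower bound.} Fix $t>\tau$, and first let $\Theta$ be finite. Let $\pi$ attain $\Lambda(t)\ge1$. Put $N_j=E\,\vartheta^{\otimes j}$ for $\vartheta\sim\pi$, and $M_j=N_j/\norm{N_j}$, with $M_j=0$ if $N_j=0$. Expanding \eqref{eq:equilibrium} with $s=t$ gives, for $\theta\in\Theta$,
\[
\sum_{j\ge1}\frac{t^j}{j!}\norm{N_j}\inner{M_j}{\theta^{\otimes j}}\ge\sum_{j\ge1}\frac{t^j}{j!}\norm{N_j}^2\ge e-1 .
\]
By Cauchy--Schwarz, $\sum_{j\ge1}t^j\inner{M_j}{\theta^{\otimes j}}^2/j!\ge e-1>1$. So for some $j$, the $j$-th term exceeds $2^{-j}$. As $j!\ge(j/e)^j$, we get $[\theta]_M^2\ge1/(2et)$.

For a fixed $\theta$, only the indices $j\le2et\norm\theta^2$ can produce this inequality. It is therefore a closed condition on $M$ in the product of the unit balls. Compactness of that product extends the conclusion to infinite $\Theta$.

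\noindent\textbf{Part (iv), upper bound.} Suppose that $[\theta]_M^2>1/t$ on $\Theta$, and let $\pi$ be any prior on $\Theta$. The sets $\{\pm\inner{M_j}{\theta^{\otimes j}}\ge(j/t)^{j/2}\}$ cover $\Theta$. Since $2\sum_{j\ge1}4^{-j}<1$, one of them has mass at least $4^{-j}$. Under the prior conditioned on this set, \eqref{eq:moments} gives $E\inner\theta{\theta'}^j\ge(j/t)^j$, and hence $Ee^{s\inner\theta{\theta'}}\ge(s/t)^j$. Under $\pi$ itself, it follows that $Ee^{s\inner\theta{\theta'}}\ge(s/(16t))^j$. This is at least $e$ when $s=16et$, so $\tau\le16et$.
\end{proof}

\section{Adapting to arbitrary predictions}\label{app:arbitrary}

We use the standard bound
\begin{equation}\label{eq:sphere}
Ee^{\inner\xi z}\le\exp\big(R^2\norm z^2/(2N)\big)
\end{equation}
for $\xi$ uniform on the sphere of radius $R$ in an $N$-dimensional subspace. We also note that Theorem \ref{thm:general}(iv) with $M_2=I_d/\sqrt d$ gives
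\begin{equation}\label{eq:chisq}
\tau(\{\norm\theta\ge\epsilon\})\lesssim\sqrt d/\epsilon^2 .
\end{equation}

\subsection{Geometry of the adaptive alternative (Lemma \ref{lem:geometry})}

\begin{proof}
The first claim follows from $\norm{\PC\theta}=\sup_{v\in\mathcal H\setminus\{0\}}\inner v\theta_+/\norm v$.

Whenever the constraints are feasible, the optimality conditions for projection onto a polyhedron give
\begin{equation}\label{eq:duality}
\min\{\norm z:\hat U^Tz\ge A\}=\sup\{\inner wA:w\ge0,\ \norm{\hat Uw}\le1\}.
\end{equation}
Let $\norm\theta\ge\epsilon$. Then
\[
A_i(\epsilon,r(\theta))=\inner{\hat u_i}\theta-\frac{\norm\theta^2-\epsilon^2}{2h_i},
\]
so $z=\theta$ is feasible. Write $w_i=c\lambda_ih_i$, where $c\ge0$ and $\lambda$ is a probability vector, and let $v=\sum_i\lambda_i\hat\theta_i$. Then $\hat Uw=cv$ and
\[
\inner w{A(\epsilon,r(\theta))}=c\big[\inner v\theta-\tfrac12(\norm\theta^2-\epsilon^2)\big].
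\]
This is nonpositive if $v=0$. Maximizing over $c$ and $\lambda$ gives $\gamma(\epsilon,r(\theta))=\Gamma_\epsilon(\theta)$. If $\theta\in\Theta(\epsilon,r)$, then $r(\theta)\le r$, and so $\gamma(\epsilon,r)\le\gamma(\epsilon,r(\theta))$. In particular, the union in the lemma is contained in $\Theta_{\epsilon,\gamma}$.

Conversely, let $\theta\in\Theta_{\epsilon,\gamma}$. For $s\ge0$, put $r_i^s=(r_i(\theta)^2+2h_is)^{1/2}$, so that $A(\epsilon,r^s)=A(\epsilon,r(\theta))-s\mathbf 1$. By \eqref{eq:duality}, the map $s\mapsto\gamma(\epsilon,r^s)$ is finite, convex and lower semicontinuous on $[0,\infty)$, hence continuous. It starts at $\Gamma_\epsilon(\theta)\ge\gamma$ and is eventually zero. So it equals $\gamma$ at some $s$, and $\theta\in\Theta(\epsilon,r^s)$.
\end{proof}

\subsection{Rate at one point of a curve (Lemma \ref{lem:pad})}

\begin{proof}
The upper bound follows from \eqref{eq:chisq} and the monotonicity of $\tau$ under inclusion.

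For the lower bound, fix $0<t<g(\epsilon,\gamma)$. Then $t\epsilon^2\le\sqrt d$, and some prior on $\{\Gamma_\epsilon\ge\gamma\}$ has $Ee^{t\inner\theta{\theta'}}<e$. By \eqref{eq:moments},
\[
e-1\ge\frac{t^2}2\norm{E\,\theta\theta^T}^2\ge\frac{t^2}{2d}\big(E\norm\theta^2\big)^2,
\]
so $E\norm\theta^2\le2\sqrt d/t$. Put $R^2=4\sqrt d/t\ge\epsilon^2$. The event $\norm\theta\le R$ has probability at least $1/2$. We condition the prior on it, after which $Ee^{t\inner\theta{\theta'}}\le4e$.

\noindent\textbf{The case $d\ge3$.} If $\norm\theta\ge\epsilon$, put $\xi=0$. Otherwise, draw $\xi$ uniformly from the sphere of radius $(\epsilon^2-\norm\theta^2)^{1/2}$ in a $(d-2)$-dimensional subspace orthogonal to $\theta$ and $\PC\theta$. In this second case $\norm{\theta+\xi}=\epsilon$, and
\[
\Gamma_\epsilon(\theta+\xi)=\norm{\PC(\theta+\xi)}\ge\norm{\PC\theta}=\Gamma_\epsilon(\theta).
\]
So in both cases $\theta+\xi\in\Theta_{\epsilon,\gamma}$ and $\norm{\theta+\xi}\le R$. For $\norm z\le R$, \eqref{eq:sphere} gives
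\[
E\big[e^{t\inner\xi z}\mid\theta\big]\le\exp\Big(\frac{t^2\epsilon^2R^2}{2(d-2)}\Big)\le e^6.
\]
Now write
\[
\inner{\theta+\xi}{\theta'+\xi'}=\inner\theta{\theta'}+\inner{\xi'}\theta+\inner\xi{\theta'+\xi'},
\]
and integrate out $\xi$ and then $\xi'$. The result is $\Lambda_{\Theta_{\epsilon,\gamma}}(t)\le\log(4e^{13})<15$.

\noindent\textbf{The case $d\le2$.} Take one atom $\theta$ of the conditioned prior. If $0<\norm\theta<\epsilon$, rescale it to norm $\epsilon$, which does not decrease $\norm{\PC\theta}$. If $\theta=0$, then $\gamma=0$, and we take any vector of norm $\epsilon$. This gives a point of $\Theta_{\epsilon,\gamma}$ with $t\norm\theta^2\le4\sqrt2<15$.

In both cases, $\tau(\Theta_{\epsilon,\gamma})\ge\tau_{15}(\Theta_{\epsilon,\gamma})/15\ge t/15$.
\end{proof}

\subsection{The cost of adaptation (Theorems \ref{thm:gap} and \ref{thm:curve})}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
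By Lemma \ref{lem:geometry}, $\gamma(\epsilon,r)\le\norm{\PC\theta}$ for $\theta\in\Theta(\epsilon,r)$, with equality when $(\epsilon,r)=(\norm\theta,r(\theta))$. Hence the union of all $\Theta(\epsilon,r)$ with $n\ge G/\gamma^2(\epsilon,r)$ is exactly $\{\norm{\PC\theta}^2\ge G/n\}$. By scaling, this set has $\tau=n\D/G$. Theorem \ref{thm:general} shows that a valid test can be powerful on it if and only if $G\gtrsim\D$. A Bonferroni combination with the chi-squared test supplies the term $\sqrt d/\epsilon^2$. The point mass at $\hat u_1$ shows that $\D\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
\textbf{Part (i).} If $\tilde\epsilon$ has Property \ref{prop:inv} and $\tilde\epsilon(r)=\epsilon$, then $\Theta(\tilde\epsilon)\supseteq\Theta_{\epsilon,\gamma}$ by Lemma \ref{lem:geometry}. Equality holds for the curve that equals $\epsilon$ on $\{r':\gamma(\epsilon,r')=\gamma\}$ and $\infty$ elsewhere, and this curve has Property \ref{prop:inv}. Now apply Lemma \ref{lem:pad} and Theorem \ref{thm:general}.

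\noindent\textbf{Part (ii).} Let $C$ be a large constant. Let $T$ be the union of those sets $\{\Gamma_0\ge c\}$, $c>0$, for which $\tau(\{\Gamma_0\ge c\})\le n/C$. These sets are nested, so every finite subset of $T$ lies in one of them. Hence $\tau(T)\le n/C$. By Theorem \ref{thm:general} at level $\alpha/2$ and a Bonferroni combination, one valid test is powerful on
\[
2T\cup\{\theta:n\norm\theta^2\ge C\sqrt d\}.
\]
Suppose that $n\ge Cg(\epsilon,\gamma/2)$ and $\theta\in\Theta(\sqrt2\,\epsilon,r)$. If $n\ge C\sqrt d/\epsilon^2$, then $\theta$ lies in the second set. Otherwise $\gamma>0$ and, since $\Gamma_0\le\Gamma_\epsilon$,
\[
\tau(\{\Gamma_0\ge\gamma/2\})\le\tau(\{\Gamma_\epsilon\ge\gamma/2\})\le n/C.
\]
Moreover $\norm\theta^2-\epsilon^2\ge\norm\theta^2/2$, so
\[
\gamma\le\Gamma_\epsilon(\theta)\le\sup_{v\in\mathcal H\setminus\{0\}}\frac{[\inner v\theta-\norm\theta^2/4]_+}{\norm v}=2\Gamma_0(\theta/2).
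\]
Thus $\theta\in2T$.
\end{proof}

It remains to check the two claims made after Theorem \ref{thm:curve}. The bound $\D(\epsilon,\gamma)\le\D$ follows from $\Gamma_\epsilon(\theta)\le\norm{\PC\theta}$. For orthogonal predictions and $\gamma\le\epsilon$, take the sparse vector used by \citet{kania}, namely $\theta=\gamma s^{-1/2}\sum_{i\le s}\hat u_i$ with $s=\lceil\sqrt m\rceil$. Its orbit lies in $\{\Gamma_\epsilon\ge\gamma\}$, and $\norm\theta_\star^2\lesssim\gamma^2/\sqrt m$. Lemma \ref{lem:orbit} gives $\D(\epsilon,\gamma)\gtrsim\sqrt m$, which matches $\D\lesssim\sqrt m$.

\section{Adapting to equicorrelated predictions}\label{app:equi}

Write $x=\bar x\mathbf 1+y$ with $\sum_iy_i=0$. The vector $\bar x\mathbf 1$ is the average of the permutations of $x$, so
\begin{equation}\label{eq:center}
\norm y_\phi\le2\norm x_\phi .
\end{equation}

\subsection{Performance of the explicit test (Lemma \ref{lem:explicit})}

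\begin{proof}
The first and third tests in \eqref{eq:explicit} have level $\alpha/3$. They are powerful when the first and third entries of $\norm\theta_\star$, respectively, exceed $C/\sqrt n$.

Let $T$ be the second statistic and put $\mu=\sqrt n\,x(\theta)$, so that $Z\sim\mathcal N(\mu,I_m)$. We have
\[
Ee^{Z_i^2/8}=\sqrt{4/3}\;e^{\mu_i^2/6},\qquad Ee^{Z_i^2/4}=\sqrt2\;e^{\mu_i^2/2}.
\]
Under the null, $T$ is centered with variance at most $m$, so this test also has level $\alpha/3$. Its power is nondecreasing in each $|\mu_i|$. Suppose that $\norm\mu_\phi\ge C$, and let $C_1\ge1$ be a large constant that is fixed before $C$.

\noindent\textbf{One large coordinate.} Suppose that $\mu_i^2\ge C_1\log(em)$ for some $i$. We may set the other coordinates of $\mu$ to zero. With probability at least $1-\beta/2$, the other terms of $T$ then sum to at least $-\sqrt{2m/\beta}$. With probability at least $1-\beta/2$, we have $|Z_i|\ge|\mu_i|/2$, so that $e^{Z_i^2/8}\ge(em)^{C_1/32}$. For large $C_1$, these two events force rejection.

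\noindent\textbf{No large coordinate.} Otherwise, we may replace the mean of $Z$ by $\mu/\sqrt{C_1}$. Put $w_i=\phi(\mu_i/\sqrt{6C_1})$ and $W=\sum_iw_i$. Then $1+w_i\le(em)^{1/6}$. If $C^2\ge6C_1$, convexity gives
\[
W\ge\frac{C^2}{6C_1}\sum_i\phi(\mu_i/C)\ge\frac{C^2}{6C_1}\sqrt m .
\]
Moreover,
\[
ET=\sqrt{4/3}\;W,\qquad\operatorname{Var}T\le\sqrt2\sum_i(1+w_i)^3\le\sqrt2\,\big(m+3(em)^{1/3}W\big).
\]
For large $C$, Chebyshev's inequality gives power at least $1-\beta$.
\end{proof}

\subsection{Optimality of the explicit test (Lemma \ref{lem:orbit})}

\begin{proof}
We may assume that $\theta\neq0$. Use the uniform prior on the orbit, and put $t=1/(8\norm\theta_\star^2)$. The overlap of two draws is distributed as
\[
m\bar x^2+\sum_iy_iy_{\sigma(i)}+\inner\xi{\theta^\perp}.
\]
Here $\sigma$ is a uniform permutation and $\xi$ is an independent uniform rotation of $\theta^\perp$. The first term contributes a factor of at most $e^{1/8}$ to the exponential moment. By \eqref{eq:sphere}, the third contributes at most $e^{1/128}$.

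For the middle term, put $z=\sqrt{2t}\,y$. By \eqref{eq:center}, $\sum_i\phi(z_i)\le\sqrt m$. The entries of a uniformly permuted vector are negatively associated \citep{joagdev}. Thus, for nonnegative functions of distinct entries that are all nondecreasing or all nonincreasing, the mean of the product is at most the product of the means. We split the indices by the sign of $z_i$, apply Cauchy--Schwarz, and use this fact on each group. Since $\sum_jz_j=0$, we obtain
\[
E\exp\Big(t\sum_iy_iy_{\sigma(i)}\Big)\le\prod_i\Big(\frac1m\sum_je^{z_iz_j}\Big)^{1/2}\le\exp\Big(\frac1{2m}\sum_{i,j}\big(e^{z_iz_j}-1-z_iz_j\big)\Big).
\]
The inequality $ue^{u/2}\le e^u-1$ for $u\ge0$ gives
\[
e^{z_iz_j}-1-z_iz_j\le\tfrac12z_i^2z_j^2\,e^{(z_i^2+z_j^2)/2}\le\tfrac12\phi(z_i)\phi(z_j).
\]
So the middle term contributes at most $e^{1/4}$. Altogether, $\Lambda_{\mathcal G\theta}(t)<1$.
\end{proof}

\subsection{Closed form (Theorem \ref{thm:equi})}

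\begin{proof}
The first claim is Lemma \ref{lem:explicit}. By Lemmas \ref{lem:explicit} and \ref{lem:orbit} and Theorem \ref{thm:general}, every $\mathcal G$-invariant set $\Theta$ satisfies
\[
n_*(\Theta)\asymp\tau(\Theta)\asymp\sup_{\theta\in\Theta}\norm\theta_\star^{-2}.
\]
If the predictions have equal norms and $\tilde\epsilon$ is symmetric, then $\Theta(\tilde\epsilon)$ is invariant. This proves the second claim. The set $\{\norm{\PC\theta}\ge1\}$ is invariant for any norms, so
\[
\D\asymp\sup_{\theta\ne0}\frac{\norm{\PC\theta}^2}{\norm\theta_\star^2}.
\]
To evaluate this, note that $\norm{\PC\theta}$ is the supremum of $\inner{\hat Uw}\theta_+/\norm{\hat Uw}$ over probability vectors $w$. With $\lambda^2=1+(m-1)\rho$,
\[
\inner{\hat Uw}\theta=\lambda\bar x+\sqrt{1-\rho}\,\inner wy,\qquad
\norm{\hat Uw}^2=\rho+(1-\rho)\norm w^2\ge\max\Big\{\frac{\lambda^2}m,\ \rho,\ \norm w^2\Big\}.
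\]
Put $f(s)=s\log(1+\sqrt m/s)$.

\noindent\textbf{Upper bound.} Let $s=\min(m,\lceil1/\rho\rceil)$. Any entry of $y$ outside the $s$ largest is at most $y_{(s)}/\sqrt s$ in absolute value, and such entries exist only if $s\ge1/\rho$. Hence
\[
\inner wy\le(\norm w+\sqrt\rho)\,y_{(s)}\le2\norm{\hat Uw}\,y_{(s)}.
\]
By \eqref{eq:tops} and \eqref{eq:center},
\[
\norm{\PC\theta}\le\sqrt m\,|\bar x|+2\sqrt{1-\rho}\;y_{(s)}\le\Big(1+4\sqrt{(1-\rho)f(s)}\Big)\norm\theta_\star .
\]

\noindent\textbf{Lower bound.} Let $s'=\min(\lfloor m/2\rfloor,\lceil1/\rho\rceil)$, and let $S$ be a set of $s'$ indices. Take $\theta$ in the span of the predictions with $x(\theta)=\mathbf 1_S-(s'/m)\mathbf 1$. By \eqref{eq:center}, $\norm\theta_\star^2\le4/\log(1+\sqrt m/s')$. For $w=\mathbf 1_S/s'$, we have $\inner wy\ge1/2$ and $\norm{\hat Uw}^2\le\rho+1/s'\le3/s'$. Hence $\norm{\PC\theta}^2\ge(1-\rho)s'/12$, and $\D\gtrsim(1-\rho)f(s')$. Also $\D\ge1$.

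Finally, $f$ is increasing, $f(s)/s$ is decreasing, and $f(s)\asymp\sqrt m$ for $s\ge\sqrt m$. Therefore $f(s)\asymp f(s')\asymp f(1/\rho)$, which gives \eqref{eq:Drho}.
\end{proof}

\end{document}
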